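# The most exciting martingale between arbitrary marginals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We minimize Gantert's specific relative entropy over continuous martingales with arbitrary square-integrable marginals on $\mathbb R^d$. We characterize when the value is finite. In that case the optimizer exists, is unique, and is a smooth diffusion governed by a parabolic Monge–Ampère equation. It is the scaling limit of the discrete-time maximum-entropy martingales. The optimal values converge at the sharp rate $(\log n)/n$, uniformly in the marginals. We also prove that Aldous's lattice game, with $n$ steps and mesh $1/N$, converges to the Aldous martingale when $1\ll n\ll N^2$.

## 1. Introduction

Let $\mu\preceq\nu$ be probability measures on $\mathbb R^d$ in convex order, with finite second moments. Let $\mathcal M$ be the class of continuous square-integrable martingales $(X_t)_{t\in[0,1]}$, on arbitrary filtered spaces, with $d\langle X\rangle_t=\Sigma_t\,dt$. Let $\mathcal M(\mu,\nu)$ consist of those with $X_0\sim\mu$ and $X_1\sim\nu$. As in [2], we use the integral form of Gantert's specific relative entropy [11]:
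$$h(X)=\tfrac12E\int_0^1(\operatorname{tr}\Sigma_t-\log\det\Sigma_t-d)\,dt .$$
The trace term is fixed by the marginals. Minimizing $h$ therefore amounts to solving
$$S(\mu,\nu)=\sup_{X\in\mathcal M(\mu,\nu)}S(X),\qquad S(X)=\tfrac12E\int_0^1\log\det\Sigma_t\,dt .$$

### Previous results

Motivated by a question of Aldous [1], Backhoff-Veraguas and Beiglböck [2] solved the case where $\mu$ is a point mass and $\nu$ lives on $\{0,1\}$. The optimizer is the *Aldous martingale*
$$dM_t=\frac{\sin(\pi M_t)}{\pi\sqrt{1-t}}\,dB_t .$$
Backhoff, Wang and Zhang [5] solved the case where $\mu$ is a point mass and $\nu$ lives on the vertices of a simplex. In both cases the terminal constraint needs no Lagrange multiplier, and time separates from space. Guo, Howison, Possamaï and Reisinger [12] solved a two-player variant with early termination. In these papers, discrete entropy maximization serves as motivation.

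For general marginals, the obstacle is that the cost is not superlinear in $\Sigma$. Optimizing sequences could develop jumps or singular quadratic variation, so the existence theory of [18] does not apply. Benamou, Chazareix, Hoffmann, Loeper and Vialard [7] prove existence and convergence of discretized values under three restrictions: bounds $\lambda I\le\Sigma\le\Lambda I$, a higher-moment constraint on increments, and penalized marginals. Buet-Golfouse, Després, Ren and Zhang [8] prove existence and duality for a different, superlinear entropy. A structure theory for general marginals is known for the quadratic cost, where it leads to Bass martingales [3, 4].

### New results

Throughout, $c$ and $C$ denote positive constants depending only on $d$. Further dependence is shown by subscripts.

**Theorem 1 (the optimizer).** *Suppose $S(\mu,\nu)>-\infty$.*

*(a) There is a maximizer $M\in\mathcal M(\mu,\nu)$, unique in law. There are an open set $\Omega$ with convex components and $\mu(\Omega)=1$, and a function $v\in C^\infty([0,1)\times\Omega)\cap C([0,1]\times\Omega)$ satisfying*
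$$v_t+\tfrac12\log\det D^2v=0,\qquad D^2v>0,\tag{1}$$
*such that $M$ stays in $\Omega$ for $t<1$ and is the unique strong solution of*
$$dM_t=a(t,M_t)^{1/2}\,dB_t,\qquad a=(D^2v)^{-1},\qquad M_0\sim\mu.\tag{2}$$

*(b) Let $\Omega(x)$ be the component containing $x$. For $\mu$-a.e. $x$, its closure is the closed convex hull of the support of $\operatorname{Law}(M_1\mid M_0=x)$. Every martingale coupling $\mu(dx)\pi_x(dy)$ of $\mu$ and $\nu$ satisfies $\pi_x(\overline{\Omega(x)})=1$ for $\mu$-a.e. $x$. Thus the components form the irreducible paving of De March and Touzi [9].*

*(c) For $t<1$ and $e\in\mathbb R^d$,*
$$|D^3v[e,e,e]|\le\frac{2}{\sqrt{1-t}}\,D^2v[e,e]^{3/2},\tag{3}$$
*and almost surely*
$$c\,E\big[|e\cdot(M_1-M_t)|\,\big|\,\mathcal F_t\big]\le\sqrt{(1-t)\,e^\top a(t,M_t)e}\le C\,E\big[|e\cdot(M_1-M_t)|\,\big|\,\mathcal F_t\big].\tag{4}$$

*(d) The process $\log\det a(t,M_t)$ is a martingale on $[0,1)$, and $S(\mu,\nu)=\frac12\int\log\det a(0,x)\,\mu(dx)$.*

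*(e) Every maximizing sequence converges to $M$ in the $2$-Wasserstein distance on $C([0,1];\mathbb R^d)$.*

The Aldous martingale shows that the constant $2$ in (3) is optimal. Section 7 proves a converse to (a) under an integrability assumption, which is automatic when $\mu$ is a point mass.

Write $H$ for differential entropy, with $H=-\infty$ for laws without a density. For a square-integrable martingale $Z=(Z_0,\dots,Z_n)$ put
$$S_n(Z)=\frac1nH(Z_1,\dots,Z_n\mid Z_0)-\frac d2\log\frac{2\pi e}{n}.$$
Let $S_n(\mu,\nu)$ be its supremum subject to $Z_0\sim\mu$ and $\operatorname{Law}Z_n\preceq\nu$. By Strassen's theorem, this constraint says that one more martingale step reaches $\nu$. We do not count the entropy of that step, since $\nu$ may be singular.

**Theorem 2 (scaling limit).** *For all $\mu\preceq\nu$ and $n\ge1$,*
$$S_n(\mu,\nu)\le S(\mu,\nu)\le S_n(\mu,\nu)+C\,\frac{1+\log n}{n}.$$
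*The order of this uniform bound is optimal, already for $d=1$. If the values are finite, the discrete problem has a maximizer $Z^n$, unique in law. It can be coupled with $M$ so that $E\sup_{t\le1}|Z^n_{\lfloor nt\rfloor}-M_t|^2\to0$.*

For a law $\rho$ with mean $x$, let $K(\rho)$ be the compact convex set with support function $e\mapsto\int|e\cdot(y-x)|\,\rho(dy)$.

**Theorem 3 (finiteness).** *Up to an additive error of at most $C$, and with $-\infty$ allowed,*
$$S(\mu,\nu)=\sup_\pi\int\log\operatorname{vol}K(\pi_x)\,\mu(dx),$$
*where $\pi$ ranges over martingale couplings. In particular, $S(\delta_x,\nu)$ is finite if and only if $\nu$ is not supported in a hyperplane. For $d=1$,*
$$S(\mu,\nu)>-\infty\iff\int\log U\,d\mu>-\infty,\qquad U(y)=\int|y-z|\,(\nu-\mu)(dz).$$

Finally, consider Aldous's model [1] with $d+1$ players. Let $\Delta=\{x:x_i\ge0,\ \sum x_i\le1\}$, let $x_0$ be a rational interior point, and let $\nu$ be the law on the vertices with mean $x_0$. For $N$ with $Nx_0\in\mathbb Z^d$, consider martingales $(\hat Z_0,\dots,\hat Z_{n+1})$ on $\Delta\cap N^{-1}\mathbb Z^d$ that start at $x_0$ and end at a vertex. Let $\hat Z$ maximize the Shannon entropy $\mathsf H$ of the path.

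**Theorem 4 (Aldous's lattice game).** *If $n\to\infty$ and $n/N^2\to0$, then*
$$\frac1n\mathsf H(\hat Z)=\frac d2\log\frac{2\pi eN^2}{n}+S(\delta_{x_0},\nu)+o(1).$$
*Moreover, under a suitable coupling, $\sup_{t\le1}|\hat Z_{\lfloor nt\rfloor}-M_t|\to0$ in probability.*

For two players, the limit in this regime is therefore the martingale of [2], rather than that of [12]. We do not treat $n$ of order $N^2$ or larger.

**Method.** We first prove affine-invariant estimates for (1) that do not depend on the terminal condition. They give compactness of the dual optimizing sequence, which replaces the missing compactness of the primal problem. Estimate (4) then excludes a jump at time $1$.

## 2. Estimates independent of the terminal condition

Let $\mathcal C$ be the convex cone of $C^2$ functions $\psi$ with $\lambda I\le D^2\psi\le\Lambda I$ for some $0<\lambda\le\Lambda$. We use the following theorem of Huang [14, Theorem 1.1], after a linear change of time.

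> For $\psi\in\mathcal C$ there is a continuous function $v=v^\psi$ on $(-\infty,1]\times\mathbb R^d$ with $v(1,\cdot)=\psi$, which is smooth and solves (1) for $t<1$. It satisfies $\lambda I\le D^2v\le\Lambda I$. Each spatial derivative of order at least three is bounded on $\{t\le1-\varepsilon\}$, for every $\varepsilon>0$.

Call solutions with these properties *regular*. We write $\tau=1-t$, $a=(D^2v)^{-1}$ and $\|e\|^2=D^2v[e,e]$.

**Lemma 5.** *Every regular solution satisfies*
$$|D^3v[e,e,f]|\le2\tau^{-1/2}\|e\|^2\|f\|,\qquad v_{tt}\le\frac d{2\tau}.$$

The first estimate says that $v/\tau$ is self-concordant in the sense of [17]. Such estimates go back to Calabi. See [15] for this flow and [10, 13] for the elliptic analogue. We give a direct proof with the optimal constant. The second estimate is of Aronson–Bénilan type.

*Proof.* A symmetric trilinear form on a Euclidean space attains its norm on the diagonal, so we may take $f=e$. Put $u(\tau,x)=v(1-\tau,x)$, so that $2u_\tau=\log\det D^2u$. Let $\mathcal L=2\partial_\tau-a^{ij}\partial_{ij}$.

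Fix $0<\varepsilon<T$. Let $\Gamma$ be the supremum of $\sqrt{\tau-\varepsilon}\,u_{eee}/u_{ee}^{3/2}$ over $\tau\in[\varepsilon,T]$, $x\in\mathbb R^d$ and $e\ne0$. It is finite, and we may assume it is positive.

We may also assume it is attained. Indeed, translate $u$ in space along a maximizing sequence, subtract affine functions of $x$, and pass to a smooth limit using the derivative bounds. After a linear change of variables and the addition of a multiple of $\tau$, we have $D^2u=I$ and $e=e_1$ at the maximum point.

Put $w(\tau)=\Gamma/\sqrt{\tau-\varepsilon}$. The function
$$G(\tau,x,e)=u_{eee}-w\,u_{ee}^{3/2}$$
is nonpositive and vanishes at that point, where all the following expressions are evaluated. Stationarity in $e$ gives $u_{11i}=w\delta_{1i}$. We may therefore rotate so that $(u_{1ij})=\operatorname{diag}(\lambda_1,\dots,\lambda_d)$ with $\lambda_1=w$. Stationarity in $x_1$ gives $u_{1111}=\frac32w^2$.

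For $i\ge2$, the second derivative of $G$ in the direction $(\alpha e_i,\beta e_i)$ of the variables $(x,e)$ is
$$\alpha^2G_{x_ix_i}+6\alpha\beta(u_{11ii}-w\lambda_i)+3\beta^2(2\lambda_i-w)\le0 .$$
Taking $\alpha=0$ gives $\lambda_i\le w/2$. Taking $\alpha=1$ and $\beta=-\lambda_i/2$ gives
$$G_{x_ix_i}\le3\lambda_iu_{11ii}-\tfrac94w\lambda_i^2-\tfrac32\lambda_i^3 .$$

Differentiating the equation yields $\mathcal Lu_{11}=-\sum\lambda_i^2$ and $\mathcal Lu_{111}=\sum(-3\lambda_iu_{11ii}+2\lambda_i^3)$. Since $|\nabla u_{11}|=w$,
$$\mathcal LG=\sum_i\left(-3\lambda_iu_{11ii}+2\lambda_i^3+\tfrac32w\lambda_i^2\right)+\tfrac34w^3+\frac w{\tau-\varepsilon}.$$
We have $G_\tau\ge0$ and $G_{x_1x_1}\le0$. The terms $u_{11ii}$ with $i\ge2$ cancel, leaving
$$0\le\mathcal LG+\sum_iG_{x_ix_i}\le-\frac{w^3}4+\sum_{i\ge2}\lambda_i^2\left(\frac{\lambda_i}2-\frac{3w}4\right)+\frac w{\tau-\varepsilon}\le-\frac{w^3}4+\frac w{\tau-\varepsilon}.$$
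Hence $\Gamma\le2$. Now let $\varepsilon\downarrow0$.

For the second estimate put $p=u_{\tau\tau}$ and $P=a^{1/2}(D^2u_\tau)a^{1/2}$. Then $2p=\operatorname{tr}P$ and $\mathcal Lp=-\operatorname{tr}P^2\le-4p^2/d$. As before, we may assume that a positive supremum of $(\tau-\varepsilon)p$ is attained. At that point $0\le2p-4(\tau-\varepsilon)p^2/d$, so $(\tau-\varepsilon)p\le d/2$. ∎

**Normalization.** Given $(t_0,x_0)$ with $\tau=1-t_0>0$, put $A=(\tau a(t_0,x_0))^{1/2}$ and $\kappa=\frac12\log\det a(t_0,x_0)$. Then
$$\tilde v(s,z)=\tau^{-1}v(t_0+\tau s,\,x_0+Az)-\kappa s\tag{5}$$
is again a regular solution. It is *normalized*, meaning that $D^2\tilde v(0,0)=I$.

**Lemma 6.** *There is $r\in(0,1/2)$, depending only on $d$, such that every normalized regular solution satisfies $\frac12I\le D^2v\le2I$ on $\{|t|\le r,\ |x|\le r\}$. On this set, each space-time derivative of $D^2v$ is bounded in terms of $d$ and its order.*

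*Proof.* Let $\mathcal T\subset[-\frac12,\frac12]$ be the largest interval containing $0$ on which $\frac23I\le D^2v(t,0)\le\frac32I$. By Lemma 5, along a line with direction $f$, the function $\|f\|^{-1}$ is $\tau^{-1/2}$-Lipschitz, and
$$|\partial_f\log\|e\|^2|\le2\tau^{-1/2}\|f\|.\tag{6}$$
So there is an absolute $r_0>0$ such that $\frac12I\le D^2v\le2I$ on $\mathcal T\times B_{r_0}$. On this set $|D^3v|\le C$, and (1) gives $|\nabla v_t|\le C$.

For $t,t'\in\mathcal T$, the map $F=\nabla v(t,\cdot)-\nabla v(t',\cdot)$ thus satisfies $|F|\le C|t-t'|$ and $|D^2F|\le C$ on $B_{r_0}$. Taylor's formula gives $|DF|\le C|t-t'|^{1/2}$ on $B_{r_0/2}$. Consequently $\mathcal T\supset[-c,c]$, and $D^2v$ is uniformly Hölder on $[-c,c]\times B_{r_0/2}$.

The derivatives $\partial_iv$ solve the linear equation $(\partial_t+\frac12a^{jk}\partial_{jk})\partial_iv=0$. Interior Schauder estimates and repeated differentiation finish the proof. ∎

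Put $W=\log\operatorname{tr}(a+a^{-1})$. Under (5) we have $a=\tau^{-1}A\tilde aA$ and $a^{-1}=\tau A^{-1}\tilde a^{-1}A^{-1}$. At the origin, the first and second derivatives of $\tilde a$ and $\tilde a^{-1}$ lie between $-CI$ and $CI$. Hence those of $W$ in $(s,z)$ are bounded by $C$. In the original variables, every regular solution therefore satisfies
$$\pm a_t\le\frac C\tau a,\qquad |v_{tt}|+|W_t|+|a^{1/2}\nabla v_t|^2\le\frac C\tau,\qquad \nabla W\nabla W^\top\le\frac C\tau a^{-1},\qquad\pm D^2W\le\frac C\tau a^{-1}.\tag{7}$$

## 3. Duality through time discretization

Call $X\in\mathcal M$ *admissible* if $X_0\sim\mu$ and $\operatorname{Law}X_1\preceq\nu$. Let $\bar S<\infty$ be the supremum of $S(X)$ over admissible $X$. Section 5 will show that $\bar S=S(\mu,\nu)$. Define
$$\Phi(\Sigma|a)=\tfrac12\big(\operatorname{tr}(a^{-1}\Sigma)-\log\det(a^{-1}\Sigma)-d\big)\ge0,\qquad J(\psi)=\int\psi\,d\nu-\int v^\psi(0,\cdot)\,d\mu-\frac d2 .$$
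For $X\in\mathcal M$ and $v=v^\psi$, Itô's formula and (1) give
$$E\psi(X_1)-Ev(0,X_0)-S(X)-\frac d2=E\int_0^1\Phi(\Sigma_t|a(t,X_t))\,dt.\tag{8}$$
The stochastic integral is a true martingale because $\nabla v$ has linear growth. In particular, $\bar S\le\inf_{\mathcal C}J$.

The next lemma uses the Bass construction, as in [3].

**Lemma 7.** *For every square-integrable martingale $(Z_0,\dots,Z_n)$ there is $X\in\mathcal M$ with $(X_{k/n})_k\sim Z$ and $S(X)\ge S_n(Z)$.*

*Proof.* Put $\delta=1/n$ and $\gamma_s=\mathcal N(0,sI)$. Let $\rho$ be the conditional law of one step given the past. Let $\nabla\phi$ be the Brenier map from $\gamma_\delta$ to $\rho$, chosen measurably in the past [19, Corollary 5.22]. Interpolate the step by $E[\nabla\phi(B_\delta)\mid\mathcal F_t]$, using a new Brownian motion $B$. Its volatility is
$$\sigma_t=(D^2\phi*\gamma_{\delta-t})(B_t)\ge E[D^2_{ac}\phi(B_\delta)\mid\mathcal F_t],$$
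where $D^2_{ac}\phi$ is the absolutely continuous part of the Hessian.

If $\rho$ has a density, then $\gamma_\delta=\rho(\nabla\phi)\det D^2_{ac}\phi$ almost everywhere [16]. By concavity of $\log\det$,
$$E\log\det\sigma_t\ge E\log\det D^2_{ac}\phi(B_\delta)=H(\rho)-\tfrac d2\log(2\pi e\delta).$$
Integrate in time and sum over the steps. ∎

**Lemma 8.** *For $\psi\in\mathcal C$ and $n\ge1$ there is a square-integrable martingale $Z$ with $Z_0\sim\mu$ and*
$$F(Z,\psi):=S_n(Z)+\int\psi\,d\nu-E\psi(Z_n)\ge J(\psi)-\varepsilon_n,\qquad\varepsilon_n=C\frac{1+\log n}n .$$

*Proof.* For $0<\delta\le\tau=1-t$ and $x\in\mathbb R^d$ we construct a centered, bounded step $\xi$ with
$$Ev(t+\delta,x+\xi)-v(t,x)\le\delta\left(H(\xi)-\tfrac d2\log(2\pi\delta)\right)+C\delta^2/\tau.\tag{9}$$
This inequality is invariant under (5), with $\delta$ replaced by $\delta/\tau$ and $\xi$ by $A^{-1}\xi$. So assume that $v$ is normalized and $(t,x)=(0,0)$.

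Let $\xi$ have law $\gamma_\delta$ conditioned on $B_r$, and put $p=\gamma_\delta(B_r)$. Then $-\log p\le C\delta$, and
$$\delta\left(H(\xi)-\tfrac d2\log(2\pi\delta)\right)=\tfrac12E|\xi|^2+\delta\log p .$$
By Lemma 5,
$$v(\delta,y)-v(0,y)-\delta v_t(0,y)\le\frac d2\int_0^\delta\frac{\delta-s}{1-s}\,ds\le\frac d2\delta^2 .$$
Note that $v_t(0,0)=0$. Lemma 6, Taylor's formula and the symmetry of $\xi$ give
$$Ev(0,\xi)\le v(0,0)+\tfrac12E|\xi|^2+C\delta^2,\qquad Ev_t(0,\xi)\le C\delta .$$
This proves (9).

Use these steps, with $\delta=1/n$, as the transitions of a Markov chain $Z$. Summing (9) gives the claim, since the errors add up to $\frac Cn\sum_{j\le n}1/j$. ∎

**Proposition 9.** *We have*
$$S_n(\mu,\nu)\le\bar S\le\inf_{\mathcal C}J\le S_n(\mu,\nu)+\varepsilon_n .$$
*In particular $\bar S=\inf_{\mathcal C}J$. If $S_n(\mu,\nu)$ is finite, it is attained by a unique law.*

*Proof.* The first two inequalities follow from Lemma 7 and (8).

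Let $\mathcal Z$ be the convex set of laws $Q$ of square-integrable martingales with $Z_0\sim\mu$ and $S_n>-\infty$. Given $\psi\in\mathcal C$, choose $\lambda>0$ with $D^2\psi\ge2\lambda I$. Let $G$ be the law of the Gaussian walk started from $\mu$ with step covariance $I/(n\lambda)$. Orthogonality of martingale increments gives, as in [2, Section 2],
$$F(Q,\psi)=\text{const}-\tfrac1n\mathrm{KL}(Q|G)-E_Q\left[\psi(Z_n)-\tfrac\lambda2|Z_n|^2\right].$$
So $F(\cdot,\psi)$ is strictly concave and weakly upper semicontinuous. Its superlevel sets have bounded second moments, so they are weakly compact in $\mathcal Z$.

Fix $b<\inf J-\varepsilon_n$. The compact sets $\{F(\cdot,\psi)\ge b\}$ have the finite intersection property. Otherwise, finite-dimensional separation would give a convex combination $\psi\in\mathcal C$ with $\sup_QF(Q,\psi)\le b$, contradicting Lemma 8. Hence $\inf_\psi F(Q,\psi)\ge b$ for some $Q$.

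The cone $\mathcal C$ determines the convex order: mollify a Lipschitz convex function and add $\varepsilon|x|^2$. Thus $\inf_\psi F(Q,\psi)$ equals $S_n(Q)$ if $\operatorname{Law}Z_n\preceq\nu$, and equals $-\infty$ otherwise. This proves the third inequality. Compactness and strict concavity give the unique maximizer. ∎

## 4. Volatility and remaining displacement

Let $\rho$ have mean $x$. Then $K(\rho)=\{\int\eta(y)(y-x)\,\rho(dy):|\eta|\le1\}$. By centering $\eta$, every $z\in\frac12K(\rho)$ has such a representation with $|\eta|\le1$ and $\int\eta\,d\rho=0$. The probability measures $(1\pm\eta)\rho$ have means $x\pm z$. Jensen's inequality therefore gives
$$\tfrac12(\delta_{x-z}+\delta_{x+z})\preceq\rho\qquad\text{for all }z\in\tfrac12K(\rho).\tag{10}$$

**Lemma 10.** *Let $v=v^\psi$. Let $X$ be a martingale of class $\mathcal M$ on $[t,1]$ with $X_t=x$, and let $\rho\succeq\operatorname{Law}X_1$ have a finite second moment. Define the gap*
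$$g=\frac1\tau\left(\int\psi\,d\rho-v(t,x)-\frac12E\int_t^1(\log\det\Sigma_s+d)\,ds\right)\ge0 .$$
*Then for every $e\ne0$,*
$$(c-Cg)\sqrt{\tau\,e^\top a(t,x)e}\le\int|e\cdot(y-x)|\,\rho(dy)\le C(1+g)\sqrt{\tau\,e^\top a(t,x)e}.$$

*Proof.* The statement is invariant under (5). So assume $(t,x)=(0,0)$, $a(0,0)=I$, $|e|=1$ and $g<\infty$.

*Upper bound.* Let $z\in\frac12K(\rho)$. The martingales $(X\pm z)/2$ have entropy $S(X)-d\log2$. Applying (8) to both, and using convexity of $\psi$ and (10), we get
$$v(0,z/2)+v(0,-z/2)-2v(0,0)\le2g+2d\log2 .$$
For a unit vector $f$, Lemma 5 gives $v_{ff}(0,sf)\ge(1+|s|)^{-2}$. So the left side is at least $2(R-\log(1+R))$, where $R=|z|/2$. Hence $|z|\le C(1+g)$, which bounds the support function of $K(\rho)$.

*Lower bound.* Let $\theta=r\wedge\inf\{s:|X_s|=r\}$. Up to time $\theta$ we have $\frac12I\le a\le2I$. For such $a$,
$$e^\top\Sigma e\ge c(1+\operatorname{tr}\Sigma)-C\Phi(\Sigma|a).$$
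Indeed, if $\Phi\le1$ then $cI\le\Sigma\le CI$, and if $\Phi>1$ then $1+\operatorname{tr}\Sigma\le C\Phi$. By (8), $E\int_0^1\Phi\le g$. Therefore
$$r\int|e\cdot y|\,d\rho\ge rE|e\cdot X_\theta|\ge E(e\cdot X_\theta)^2\ge cE(\theta+|X_\theta|^2)-Cg\ge cr^2-Cg .\qquad∎$$

## 5. Proof of Theorem 1

We assume only that $\bar S>-\infty$. Choose $\psi_k\in\mathcal C$ with $J(\psi_k)\to\bar S$, and write $v_k,a_k$ for the associated functions.

### Step 1. Compactness of the coefficients

Let $\mathbb S\cup\{\infty\}$ be the one-point compactification of the open cone $\mathbb S$ of positive definite matrices. Restrict $t$ to a compact subset of $(-\infty,1)$. If $a_k(t,x)$ lies in a given compact subset of $\mathbb S$, then Lemma 6 bounds $a_k$, $a_k^{-1}$ and their derivatives on a neighborhood of $(t,x)$. The bounds and the size of the neighborhood are independent of $k$, $t$ and $x$.

The maps $a_k$ into $\mathbb S\cup\{\infty\}$ are therefore equicontinuous. Along a subsequence they converge locally uniformly to a continuous map $a$, and the convergence is smooth on the open set $\{a\ne\infty\}$. By the first inequality in (7), this set has the form $(-\infty,1)\times\Omega'$.

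We claim that $\mu(\Omega')=1$. Take an admissible $X$ with $S(X)>\bar S-\varepsilon$, and put $\rho_x=\operatorname{Law}(X_1\mid X_0=x)$. Since $S(X)>-\infty$, almost no $\rho_x$ is supported in a hyperplane.

Let $g_k(x)$ be the gap of Lemma 10 for $\psi_k$, $\rho_x$, and $X$ conditioned on $X_0=x$. Then $\int g_k\,d\mu\le J(\psi_k)-S(X)$, so $\int\liminf g_k\,d\mu\le\varepsilon$. If $\liminf g_k(x)$ is below a dimensional constant, Lemma 10 confines a subsequence of $a_k(0,x)$ to a compact subset of $\mathbb S$, so $x\in\Omega'$. Hence $\mu(\Omega')\ge1-C\varepsilon$ for every $\varepsilon$, proving the claim.

Let $\Omega$ be the union of the components of $\Omega'$ with positive $\mu$-mass.

### Step 2. Convexity and the potential

Let $x,y$ lie in one component. Integrating the Hessians along a path in that component shows that $\nabla v_k(0,y)-\nabla v_k(0,x)$ is bounded in $k$. By Cauchy–Schwarz, the length of the segment $[x,y]$ in the metric $D^2v_k(0,\cdot)$ is at most
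$$\big((y-x)\cdot(\nabla v_k(0,y)-\nabla v_k(0,x))\big)^{1/2}.$$
By (6), the Hessians along the segment are then comparable to the Hessian at $x$, uniformly in $k$. So $[x,y]\subset\Omega'$, and the components are convex.

On each component, subtract from $v_k$ the tangent plane of $v_k(0,\cdot)$ at a fixed point. Since $\partial_tv_k=\frac12\log\det a_k$, the resulting functions converge smoothly to a solution $v$ of (1) with $D^2v=a^{-1}$. Estimates (3) and (7) pass to the limit. The bound $|v_{tt}|\le C/\tau$ shows that $v$ extends continuously to $t=1$.

### Step 3. Confinement

Let $X$ be a continuous local martingale with covariance density $\Sigma$, started in $\Omega$. Suppose it is defined before the time $\zeta\le1$ at which it has left every compact subset of $\Omega$. We claim that, for $T<1$,
$$\int_0^{\zeta\wedge T}\operatorname{tr}\big(a(t,X_t)^{-1}\Sigma_t\big)\,dt<\infty\ \text{ a.s.}\quad\Longrightarrow\quad\zeta>T\ \text{ a.s.}\tag{11}$$

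By (7) and Itô's formula, the process $W(t,X_t)$ has finite total drift and finite quadratic variation on $[0,\zeta\wedge T)$. Its paths are therefore bounded there, so $a(t,X_t)$ stays in a random compact subset of $\mathbb S$. Consequently $X$ has finite quadratic variation and converges at $\zeta\wedge T$. By continuity of $a$, the limit lies in $\Omega'$, and hence in the starting component. This proves (11).

Equation (2) has locally Lipschitz coefficients, and its local solution satisfies $\operatorname{tr}(a^{-1}\Sigma)=d$. By (11), it has a unique strong solution $M$ in $\Omega$ on $[0,1)$.

### Step 4. Convergence before time 1

Call a sequence $X^m\in\mathcal M$ *asymptotically optimal* if
$$X^m_0\sim\mu,\qquad\liminf_mS(X^m)\ge\bar S,\qquad\limsup_mE\psi(X_1^m)\le\int\psi\,d\nu\quad\text{for all }\psi\in\mathcal C.$$
Such sequences exist by the definition of $\bar S$. Fix one. By (8), for each $k$,
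$$\limsup_mE\int_0^1\Phi(\Sigma_t^m|a_k(t,X_t^m))\,dt\le J(\psi_k)-\bar S .$$
For $b$ in a compact subset of $\mathbb S$, the quantity $|\Sigma^{1/2}-b^{1/2}|^2$ is at most a constant times $\Phi(\Sigma|b)$. Indeed, both are quadratic near $\Sigma=b$ and grow linearly at infinity. Letting $k\to\infty$, we obtain for every compact $L\subset\Omega$ and $T<1$
$$E\int_0^T1_L(X_t^m)\,\big|(\Sigma_t^m)^{1/2}-a(t,X_t^m)^{1/2}\big|^2dt\longrightarrow0.\tag{12}$$

For large $m$, the matrix $\Sigma^m$ is invertible almost everywhere, so $B^m=\int(\Sigma^m)^{-1/2}dX^m$ is a Brownian motion. Let $M^m$ solve (2), driven by $B^m$ and started at $X_0^m$. It has the law of $M$.

Stop both processes when either leaves $L$. By (12) and the inequalities of Doob and Gronwall, their uniform distance on $[0,T]$ tends to zero in $L^2$. Exhausting $\Omega$ by compact sets gives
$$\sup_{t\le T}|X_t^m-M_t^m|\to0\ \text{ in probability},\qquad(\Sigma^m_t)^{1/2}-a(t,M^m_t)^{1/2}\to0\ \text{ in }dt\otimes P\text{-measure}.\tag{13}$$

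By Fatou's lemma, $E\psi(M_T)\le\int\psi\,d\nu$ for $\psi\in\mathcal C$ and $T<1$. Applying Doob's inequality to $X^m$ and then Fatou's lemma gives $E\sup_{t<1}|M_t|^2<\infty$. So $M$ extends to an admissible martingale on $[0,1]$.

By (13), $\log\det\Sigma^m_t$ converges in distribution under $dt\otimes P$ to $\log\det a(t,M_t)$. The positive parts are uniformly integrable, because $E\int\operatorname{tr}\Sigma^m$ is bounded. Fatou's lemma for the negative parts gives $S(M)\ge\limsup S(X^m)$. Hence $S(M)=\bar S$.

### Step 5. There is no terminal jump

By Strassen's theorem, on an extension of the probability space there is $Y\sim\nu$ with $E[Y\mid\mathcal F_1]=M_1$. Fix $t<1$. Apply Lemma 10 conditionally on $\mathcal F_t$, to $\psi_k$, $M$ and $\rho=\operatorname{Law}(Y\mid\mathcal F_t)$. By (8) and its version on $[t,1]$, the gaps satisfy
$$(1-t)\,Eg_k\le J(\psi_k)-S(M)\longrightarrow0 .$$
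Passing to the limit along an almost surely convergent subsequence proves (4) with $Y$ in place of $M_1$. In particular,
$$E|Y-M_t|\le C\sqrt{(1-t)\,E\operatorname{tr}a(t,M_t)} .$$
Since $\int_0^1E\operatorname{tr}a(t,M_t)\,dt<\infty$, the right side tends to zero along some sequence $t\uparrow1$. Therefore $Y=M_1$.

Thus $M\in\mathcal M(\mu,\nu)$, estimate (4) holds, and $S(\mu,\nu)=\bar S$. The last equality is trivial when $\bar S=-\infty$, so it holds for all $\mu\preceq\nu$.

### Step 6. Convergence up to time 1, and uniqueness

By (13) and boundedness in $L^2$, we have $E[X_1^m\cdot M_T^m]=E[X_T^m\cdot M_T^m]\to E|M_T|^2$. Hence
$$\limsup_mE|X_1^m-M_T^m|^2\le\int|y|^2d\nu-E|M_T|^2=E|M_1-M_T|^2 .$$
Let $T\uparrow1$ and apply Doob's inequality to $X^m-M^m$. We conclude that every asymptotically optimal sequence satisfies
$$E\sup_{t\le1}|X_t^m-M_t^m|^2\longrightarrow0.\tag{14}$$
This proves (e). Applied to a constant sequence, it proves uniqueness. Parts (a) and (c) are now complete.

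### Step 7. Parts (b) and (d)

Let $X$ be admissible with $S(X)>-\infty$. Fatou's lemma in (8), with $\Phi(\Sigma|\infty)=\infty$, gives
$$E\int_0^1\Phi(\Sigma_t|a(t,X_t))\,dt\le S(M)-S(X)<\infty .$$
By (11), $X_1\in\overline{\Omega(X_0)}$ almost surely.

Given a martingale coupling $\pi$, use Lemma 7 to construct $X'\in\mathcal M$ with $(X_0',X_1')\sim\pi$. Take $X_0'=M_0$, and drive $X'$ by an independent Brownian motion. For $0<\lambda<1$, the martingale $\lambda X'+(1-\lambda)M$ is admissible. Its covariance is at least $(1-\lambda)^2a(t,M_t)$, so its entropy is finite and it ends in $\overline{\Omega(M_0)}$. Letting $\lambda\uparrow1$ gives $\pi_x(\overline{\Omega(x)})=1$ for $\mu$-a.e. $x$.

Conversely, by the support theorem for nondegenerate diffusions, the law of $M_{1/2}$ given $M_0=x$ has full support in $\Omega(x)$. Since $M_{1/2}=E[M_1\mid\mathcal F_{1/2}]$, part (b) follows.

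Differentiating (1) gives $(\partial_t+\frac12a^{ij}\partial_{ij})v_t=0$, and $2v_t=\log\det a$. By (7), the process $\log\det a(t,M_t)-\log\det a(0,M_0)$ is a martingale with second moment at most $C|\log(1-t)|$. Integrating in time proves (d). ∎

## 6. Proofs of Theorems 2–4

### Proof of Theorem 2

The bounds and the existence and uniqueness of $Z^n$ follow from Proposition 9 and $\bar S=S(\mu,\nu)$. The interpolations of $Z^n$ from Lemma 7 are asymptotically optimal, so (14) gives the convergence.

For sharpness, let $d=1$, let $\mu=\delta_1$, and let $\nu_R$ be the law on $\{0,R\}$ with mean $1$. By [2] and scaling,
$$S(\mu,\nu_R)=\log\left(\frac R\pi\sin\frac\pi R\right)\longrightarrow0\qquad(R\to\infty).$$
Let $q$ be a law on $(0,\infty)$ with mean $x$. Its relative entropy with respect to the Gamma law with shape $m$ and mean $x$ is nonnegative. This gives
$$H(q)+(m-1)\int\log y\,dq\le m\log x+b_m,\qquad b_m=\log(m-1)!+m-m\log m .$$
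Apply this to the step from $Z_{k-1}$ to $Z_k$, with $m=n-k+1$. The logarithmic terms telescope, and Stirling's formula gives
$$H(Z_1,\dots,Z_n)\le\sum_{m\le n}b_m=\frac n2\log\frac{2\pi e}n-\frac16\log n+O(1).$$
Therefore $\liminf_{R\to\infty}(S-S_n)(\mu,\nu_R)\ge\frac{\log n}{6n}-O(1/n)$. ∎

### Proof of Theorem 3

By Theorem 2, it suffices to estimate $S_1$. Let $\rho$ have mean $x$. By (10), the uniform law on $x+\frac12K(\rho)$ is dominated by $\rho$ in convex order. This gives the lower bound.

Conversely, $\rho'\preceq\rho$ implies $H(\rho')\le\log\operatorname{vol}K(\rho)+C$. This is clear if $K(\rho)$ has empty interior. Otherwise, both sides change by the same amount under linear maps, so by John's theorem we may assume $B_1\subset K(\rho)\subset B_{\sqrt d}$. Then $\int|y-x|\,d\rho'\le C$, which bounds $H(\rho')$. Given a competitor $(Z_0,Z_1)$, extend it by a martingale step to $Z_2\sim\nu$ and take $\pi=\operatorname{Law}(Z_0,Z_2)$. This gives the upper bound.

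Now let $d=1$, and let $\ell\ge0$ be measurable. Starting from $\mu$, move from $x$ to $x\pm\ell(x)$ with equal probabilities. The resulting law is dominated by $\nu$ if and only if
$$\int(\ell(x)-|x-y|)^+\,\mu(dx)\le U(y)\quad\text{for all }y.\tag{15}$$
By (10) and the first part, $S(\mu,\nu)>-\infty$ if and only if (15) has a solution with $\int\log\ell\,d\mu>-\infty$.

Since $U$ is nonnegative and $2$-Lipschitz, $\ell=U/2$ solves (15). This proves sufficiency.

For necessity, take such a solution $\ell$. Give $x$ the label $(k,j)$, where $k\ge0$ is the least integer with $2^{-k}\le\ell(x)/2$, and $j=\lfloor2^kx\rfloor$. Both $k$ and $\log(1+|j|)$ are $\mu$-integrable, so the label has finite Shannon entropy. By (15),
$$U(y)\ge2^{-k(y)}\,\mu\{x:x\text{ has the same label as }y\}.$$
Taking logarithms and integrating gives $\int\log U\,d\mu>-\infty$. ∎

### Proof of Theorem 4

The value $S=S(\delta_{x_0},\nu)$ is finite by Theorem 3. Every martingale in $\Delta$ can be completed by one step to the vertices, and that step has entropy at most $\log(d+1)$. So we may ignore the last step.

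*Lower bound.* Fix $\lambda\in(0,1)$ and put $Z=x_0+\lambda(Z^n-x_0)$, with $Z^n$ from Theorem 2. This process stays at distance at least $2\varepsilon$ from $\partial\Delta$, for some $\varepsilon=\varepsilon(\lambda,x_0)>0$. Let $V_k$ be independent and uniform on $[0,1)^d$, and round the increments coordinatewise:
$$\zeta_k=\lfloor N(Z_k-Z_{k-1})+V_k\rfloor\in\mathbb Z^d .$$
Adding independent noise does not decrease $H$, and $\mathsf H(\lfloor Y\rfloor)\ge H(Y)$. Hence
$$\mathsf H(\zeta_1,\dots,\zeta_n)\ge H(Z_1^n,\dots,Z^n_n)+nd\log(\lambda N).\tag{16}$$

The rounding is unbiased, so the error $x_0+N^{-1}\sum_{i\le k}\zeta_i-Z_k$ is a martingale. Its increments have norm at most $\sqrt d/N$. Let $\theta$ be the first time its norm reaches $\varepsilon$. By Doob's inequality,
$$P(\theta<n)\le p:=\frac{dn}{N^2\varepsilon^2}\longrightarrow0 .$$
For large $N$, the process $\tilde Z_k=x_0+N^{-1}\sum_{i\le k\wedge\theta}\zeta_i$ is a lattice martingale in $\Delta$. Moreover,
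$$\mathsf H(\zeta_1,\dots,\zeta_n)\le\mathsf H(\tilde Z)+\sum_k\mathsf H(\zeta_k1_{k>\theta}).$$

A $\mathbb Z^d$-valued variable with second moment $s$ has entropy at most $C\log(2+s)$. If it is nonzero with probability at most $p\le\frac12$, conditioning on that event improves the bound to $Cp\log(1/p)+Cp\log(2+s/p)$. We have $\sum_kE|\zeta_k|^2\le N^2+dn\le2N^2$ for large $n$. By concavity, the last sum of entropies is at most
$$Cnp\left(\log\frac1p+\log\Big(2+\frac{2d}{p^2\varepsilon^2}\Big)\right)=o(n).$$
Combine this with (16) and Theorem 2, and let $\lambda\uparrow1$. This proves the lower bound for $\mathsf H(\hat Z)$.

*Upper bound and convergence.* Put $Z_k'=\hat Z_k+\sum_{i\le k}V_i'$, where the $V_i'$ are independent and uniform on the centered cube of side $1/N$. Then
$$H(Z_1',\dots,Z_n')=\mathsf H(\hat Z_1,\dots,\hat Z_n)-nd\log N,\qquad E\psi(Z_n')\le\int\psi\,d\nu+C_\psi\frac n{N^2}\quad(\psi\in\mathcal C).$$
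Lemma 7 and (8) give $\limsup S_n(Z')\le\inf J=S$, which is the upper bound.

The lower bound shows that the interpolations of $Z'$ are asymptotically optimal, so (14) applies to them. Finally, $E\max_{k\le n}|Z_k'-\hat Z_k|^2\le Cn/N^2\to0$. ∎

## 7. A converse

**Proposition 11.** *Let $\Omega$ be open and convex, and let $v\in C^\infty([0,1)\times\Omega)\cap C([0,1]\times\Omega)$ solve (1). Suppose $M\in\mathcal M(\mu,\nu)$ stays in $\Omega$ for $t<1$ and solves (2). If $v(0,\cdot)\in L^1(\mu)$, then $S(M)>-\infty$ and $M$ is the optimizer.*

For $\mu=\delta_x$, equations (1) and (2) therefore characterize the optimizer completely. We do not claim the converse without integrability. For a nonintegrable convex function, the Jensen gap can depend on the martingale coupling [6].

*Proof.* Assume $0\in\Omega$, and let $\psi$ be the lower semicontinuous extension of $v(1,\cdot)$ to $\overline\Omega$. Convexity in space and continuity up to $t=1$ give $v(t,y)\ge-C_v(1+|y|)$ and $\liminf_{t\uparrow1}v(t,M_t)\ge\psi(M_1)$. The local martingale
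$$v(t,M_t)-\frac12\int_0^t(\log\det\Sigma_s+d)\,ds$$
is therefore bounded below by an integrable variable. Fatou's lemma gives
$$\int\psi\,d\nu-S(M)-\frac d2\le\int v(0,\cdot)\,d\mu.\tag{17}$$
In particular, $\psi\in L^1(\nu)$ and $S(M)>-\infty$.

Let $X\in\mathcal M(\mu,\nu)$ with $S(X)>-\infty$. It takes values in $\overline\Omega$. Let $\theta$ be its exit time from $B_R$. By Lemma 7 there is an independent $Y\in\mathcal M$ with $Y_0=0$ and $S(Y)>-\infty$ that stays in a compact ball inside $\Omega$.

For $0<\lambda<1$, put $X'_t=\lambda X_{t\wedge\theta}+(1-\lambda)Y_t$. Given $X_0$, this process stays in a compact subset of $\Omega$. Itô's formula, $\Phi\ge0$ and Jensen's inequality give
$$Ev(0,\lambda X_0)\le\lambda\int\psi\,d\nu+(1-\lambda)E\psi(Y_1)-S(X')-\frac d2 .$$
The covariance of $X'$ dominates that of $\lambda X$ before $\theta$, and equals that of $(1-\lambda)Y$ afterwards. Hence $\liminf_{R\to\infty}S(X')\ge S(X)+d\log\lambda$. Letting $\lambda\uparrow1$ and using Fatou's lemma on the left, we obtain
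$$\int v(0,\cdot)\,d\mu\le\int\psi\,d\nu-S(X)-\frac d2 .$$
Together with (17), this gives $S(X)\le S(M)$. ∎
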